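\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\title{A Gieseker-type Hitchin-Kobayashi correspondence for manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The theorems of Donaldson and Mabuchi deduce asymptotic Chow stability from a canonical metric on the manifold itself. We determine the asymptotic Chow stability of every small deformation of a polarized manifold of constant scalar curvature, and likewise in the relative setting of extremal metrics. The answer is a single finite-dimensional stability condition, independent of the exponent. As a consequence, balanced metrics exist and converge modulo diffeomorphisms exactly when the manifold is polystable in a Gieseker-type sense and degenerates to a smooth manifold of constant scalar curvature.
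\end{abstract}
\maketitle

\section{Introduction}

Let $(X,L)$ be a connected polarized algebraic manifold of dimension $n$. Put $V_m:=H^0(X,L^m)$, and for $m\gg1$ let $X_m\subset\PP^*(V_m)$ be the image of the Kodaira embedding. By Zhang \cite{Z}, $X_m$ is Chow polystable if and only if $c_1(L)$ contains a balanced metric of level $m$.

Donaldson \cite{D} constructed balanced metrics for all $m\gg 1$ from a constant scalar curvature K\"ahler (cscK) metric, when the automorphism group is discrete. For continuous groups there is an obstruction (cf. \cite{M1}, \cite{F}), and it need not vanish (cf. \cite{OSY}, \cite{DZ}). Mabuchi proved polystability when it vanishes \cite{M1}, and stability relative to a torus for extremal metrics \cite{M2}. The latter result was strengthened in \cite{M3}, \cite{Se}, \cite{ST}; see also \cite{H}. All these theorems start from a canonical metric on $X$. In this paper $X$ need not have one, and the obstruction need not vanish.

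By a {\it smooth test configuration} we mean a $\CC^*$-equivariant smooth polarized family over $\CC$ whose fibre over $1$ is $(X,L)$. Let $(X_0,L_0)$ be its central fibre. Let $d(m)=d_0m^n+\cdots$ and $w(m)=w_0m^{n+1}+\cdots$ be the dimension and the total weight of $H^0(X_0,L_0^m)$, and put
$$
\Ch(m):=\frac{w_0}{d_0}-\frac{w(m)}{m\,d(m)} .
$$
The coefficient of $1/m$ in this rational function is the Donaldson-Futaki invariant. We use the following terminology.
\begin{itemize}
\item $(X,L)$ is {\it Gieseker semistable} if every smooth test configuration has $\Ch(m)\geq0$ for all $m$ beyond a bound, which may depend on the configuration. It is {\it Gieseker polystable} if moreover $\Ch\equiv0$ only when $X_0\cong X$.
\item $(X,L)$ is {\it analytically semistable} if some smooth test configuration, possibly trivial, has a cscK metric in $c_1(L_0)$.
\item K\"ahler metrics $\omega_j$ on $X$ {\it converge modulo diffeomorphisms} if their pull-backs by suitable diffeomorphisms, together with those of the complex structure, converge in $C^\infty$ to a K\"ahler structure.
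\end{itemize}

\medskip\noindent
{\bf Main Theorem.} {\em {\rm(1)} For a polarized algebraic manifold $(X,L)$, the following are equivalent.
\begin{enumerate}
\item[(a)] $(X,L)$ is analytically semistable and Gieseker polystable.
\item[(b)] There are balanced metrics $\omega_m$ of all levels $m\gg1$ which converge modulo diffeomorphisms.
\item[(c)] The same holds for some infinite sequence of levels.
\end{enumerate}
In {\rm(b)}, the limit can be taken to be the cscK central fibre given by {\rm(a)}.

\smallskip\noindent
{\rm(2)} Let $(X,L)$ be analytically semistable. Then it is Gieseker polystable if and only if $X_m$ is Chow polystable for infinitely many $m$, and if and only if $X_m$ is Chow polystable for all $m\gg1$. The same is true for semistability.}

\medskip
We derive this from a local theorem, which also covers extremal metrics. Let $(M,L)$ have an extremal metric $\omega_0\in c_1(L)$, and let $T$ be a torus of automorphisms containing the flow of the extremal vector field. If $\omega_0$ is cscK, then $T$ may consist of the scalars only, and stability relative to $T$ is then ordinary stability. Let $G$ be the connected centralizer of $T$.

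In Section 2 we introduce an affine $G$-variety $S\ni0$, whose points $b$ parametrize all small $T$-equivariant deformations $(M_b,L_b)$ of $(M,L)$. We also introduce the obstruction character $\theta$ of $G$, a rational function of $m$ computed from $M$ alone. It defines $\theta$-stability on $S$ by the numerical criterion of King \cite{Ki}, read for $m\to\infty$.

\medskip\noindent
{\bf Theorem I.} {\em There exist $\delta>0$ and $m_0$ such that, for all $b\in S$ with $|b|\leq\delta$ and all $m\geq m_0$, the manifold $(M_b,L_b^m)$ is Chow semistable {\rm(}resp. polystable{\rm)} relative to $T$ if and only if $b$ is $\theta$-semistable {\rm(}resp. $\theta$-polystable{\rm)}.}

\medskip
The origin is $\theta$-polystable exactly when $\theta=0$, and this holds when $T$ contains the connected centre of $G$. Thus the case $b=0$ gives the stability theorems of \cite{D}, \cite{M1}, \cite{M2} and their stronger relative forms. For general $b$, Theorem I will be reduced to the following existence theorem.

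\medskip\noindent
{\bf Theorem II.} {\em There exist $\delta>0$ and $m_0$ such that, if $|b|\leq\delta$ and $b$ is $\theta$-polystable, then $(M_b,L_b)$ has a metric of level $m$ balanced relative to $T$ for every $m\geq m_0$. If moreover $0\in\overline{G\cdot b}$, these metrics can be chosen to converge modulo diffeomorphisms to $(M,\omega_0)$.}

\medskip
The analogy with vector bundles is as follows. A Gieseker stable bundle need not be Hermitian-Einstein, but it has balanced metrics \cite{W}, and the perturbed equation of Leung \cite{L} was introduced to treat this case. Theorem I shows that asymptotic Chow stability plays the same role for manifolds. In particular, the quotient of the $\theta$-semistable locus is projective over $S/\!\!/G$, much as the Gieseker space lies over the Uhlenbeck space. At the end of the paper we give a cscK surface with two deformations having no cscK metric. One is Chow stable for all $m\gg1$, and the other is unstable.

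The closest earlier work is that of Dervan \cite{De}. He solves certain perturbations of the cscK equation on analytically semistable manifolds, under a polynomial stability condition. He assumes discrete automorphisms and unobstructed deformations, and Chow stability is not treated there. The reduction to a slice goes back to Sz\'ekelyhidi \cite{Sz} and Br\"onnle \cite{B}. For projective bundles, the link between Chow and Gieseker stability was studied by Keller and Ross \cite{KR}.

The main difficulty is that the Hessian of the Chow norm degenerates in the directions of $G$, at a rate depending on $b$, while $S$ may be singular. We need no lower bound for the Hessian in these directions. Instead we minimize the Chow norm over a thin tube around the part of the orbit $G\cdot b$ which lies in a fixed ball. The method of \cite{D}, \cite{PS}, \cite{M2} keeps the minimum off the side of the tube. The K-energy, which is the leading term of the Chow norm, keeps it off the boundary of the ball.

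Smoothness of the central fibre is essential for this argument. We prove nothing about K-semistable manifolds which have no smooth cscK degeneration.

\section{Notation, convention and preliminaries}

Fix $(M,L)$ and an extremal metric $\omega_0=c_1(L;h_0)$. Let $\Aut(M,L)$ be the automorphism group of the pair, including the scalars $\CC^*$. Let $T_c$ be a compact torus in it which preserves $h_0$, contains the scalar circle, and has a lift of the extremal vector field in its Lie algebra. Let $T$ be its complexification, and let $G$ be the identity component of the centralizer $\Aut(M,L)^T$. By Calabi \cite{Ca}, $G$ is the complexification of its subgroup $K$ preserving $h_0$. Put
$$
\fp:=\sqrt{-1}\,\Lie K,\qquad \ft:=\sqrt{-1}\,\Lie T_c,\qquad q:=1/m .
$$

Limits of one-parameter subgroups $\lambda(t)$ are always taken as $t\to0$. We use the Hilbert-Mumford criterion in the following form (cf. \cite{Ke}). If a reductive group acts on an affine variety, every point has a limit, under some $\lambda$, in the closed orbit of its orbit closure. Conjugating any $\lambda$ within its parabolic subgroup, we can arrange that $\lambda(S^1)$ lies in a given maximal compact subgroup. This only translates the limit.

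\medskip\noindent
{\it The slice.} Choose $r$ such that $L^r$ and $L^{r+1}$ are very ample without higher cohomology. Embed $M$ in $P:=\PP^*(V_r)\times\PP^*(V_{r+1})$, so that $\mathcal L:=\mathcal O(-1,1)$ restricts to $L$. Let $\Gamma$ be the centralizer of $T$ in $\GL(V_r)\times\GL(V_{r+1})$.

Let $\mathcal H$ be the set of connected $T$-invariant submanifolds $X\subset P$, with the Hilbert polynomial of $M$, such that $\mathcal L^r|_X$ and $\mathcal L^{r+1}|_X$ have no higher cohomology and the two projections are the embeddings by their complete linear systems. This is a locally closed subset of the Hilbert scheme, and hence of the space of lines $\PP(W)$ of some $\Gamma$-module $W$. The stabilizer $\Gamma_X$ maps onto $\Aut(X,\mathcal L|_X)^T$, with a one-dimensional kernel consisting of scalars.

Let $v\in W$ represent $M$, and choose $G$-invariant decompositions $\Lie\Gamma=\Lie\Gamma_M\oplus\mathfrak m$ and $W=\CC v\oplus\mathfrak m v\oplus W'$. Regard the $G$-module $E:=\operatorname{Hom}(\CC v,W')$ as an affine subspace of $\PP(W)$, and give it a $K$-invariant Hermitian norm. The $G$-equivariant map
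\begin{equation}
\mathfrak m\times E\to\PP(W),\qquad (x,b)\mapsto \exp(x)\cdot b, \tag{2.1}
\end{equation}
is biholomorphic near the origin.

Take a $G$-invariant polynomial on $E$ which is nonzero at $0$ and vanishes on $\overline{\mathcal H\cap E}\setminus\mathcal H$. Remove its zeros from $\mathcal H\cap E$, and let $S$ be the connected component of $0$ in what remains. Then $S$ is an affine $G$-variety, possibly reducible, which contains the closure in $E$ of each of its orbits. For $b\in S$ let $M_b\subset P$ be the corresponding submanifold and $L_b:=\mathcal L|_{M_b}$. By (2.1), every small $T$-equivariant deformation of $(M,L)$ is some $(M_b,L_b)$ with $b$ small.

For small $\varepsilon>0$, the set $B_\varepsilon:=\{b\in S;\ |b|\leq\varepsilon\}$ is compact. By (2.1), for $b\in B_\varepsilon$ we have $\Lie\Gamma_{M_b}\subset\Lie\Gamma_M$. Hence the stabilizer $G_b$ satisfies
\begin{equation}
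\Lie G_b=\Lie\Aut(M_b,L_b)^T,\qquad b\in B_\varepsilon . \tag{2.2}
\end{equation}
For $m\gg1$, all $L_b^m$ are very ample, and the spaces $V_{m,b}:=H^0(M_b,L_b^m)$ form a $G$-vector bundle over $S$.

\medskip\noindent
{\bf Lemma 2.3.} {\em Let $\varepsilon$ be small and $b\in B_\varepsilon$. If $b'=\lim\lambda(t)b$ exists, then $\lambda$ has the same weights on $V_{m,b'}$ as on $V_{m,0}$.}

\medskip\noindent
{\em Proof}: We may assume $\lambda(S^1)\subset K$, so that $|b'|\leq|b|$. Up to the action of $K$ there are only finitely many fixed subspaces $E^\lambda$. So for small $\varepsilon$, the point $b'$ lies in the connected component of $0$ in $S\cap E^\lambda$. The weights are constant on this component. \qed

\medskip\noindent
{\it Relative stability.} Let $(X,L)$ be a polarized manifold with a $T$-action, and let $V_m=\oplus_\chi V_m(\chi)$ be the weight decomposition. For a one-parameter subgroup $\lambda$ of $\Aut(X,L)^T$, let $A_m(\lambda)$ be its generator on $V_m$, and write $\Tr A_m(\lambda)=w_0(\lambda)m^{n+1}+\cdots$. By Mumford \cite{Mu}, $\lambda$ acts on the Chow form $\hat X_m$ with weight $-(n+1)!\,w_0(\lambda)m^{n+1}$.

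Let $\ft_m$ be the real span of the $A_m(\lambda)$ with $\lambda$ in $T$. There is a unique $a_m\in\ft_m$ for which
\begin{equation}
\theta_m(\lambda):=w_0(\lambda)\,m^{n+1}-\Tr\big(a_mA_m(\lambda)\big) \tag{2.4}
\end{equation}
vanishes for all $\lambda$ in $T$. Its eigenvalues $a_\chi$ are rational. The number $\theta_m(\lambda)$ is invariant under conjugation and additive for commuting subgroups. By the equivariant Riemann-Roch theorem, it is a rational function of $m\gg1$. If $T=\CC^*$, then $\theta_m=d_0m^{n+1}\Ch(m)$.

Choose a positive integer $e$ divisible by $(n+1)!$ with all $ea_\chi$ integral, and consider the line
\begin{equation}
\Lambda(X):=(\CC\hat X_m)^{\otimes e/(n+1)!}\otimes\bigotimes_\chi\big(\det V_m(\chi)\big)^{\otimes ea_\chi}. \tag{2.5}
\end{equation}
It lies in a representation of $\Gamma_m:=\prod_\chi\GL(V_m(\chi))$, and $\lambda$ acts on it with weight $-e\theta_m(\lambda)$. Let $0\neq c\in\Lambda(X)$. We call $(X,L^m)$ {\it Chow semistable relative to $T$} if $0\notin\overline{\Gamma_m\cdot c}$, and {\it Chow polystable relative to $T$} if $\Gamma_m\cdot c$ is closed.

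Since $T$ fixes $c$, this is stability of $\hat X_m$ under the subgroup of $\Gamma_m$ whose Lie algebra is orthogonal to $\ft_m$, as in \cite{M3}, \cite{Se}. That subgroup contains the group $\prod_\chi\operatorname{SL}(V_m(\chi))$ of \cite{M2} as a normal subgroup, so our polystability implies stability in the sense of \cite{M2}.

For a $T_c$-invariant inner product $H$ on $V_m$, put
$$
F(c,H):=e^{-1}\log\|c\|_H^2 .
$$
On the first factor of (2.5) we use Zhang's Chow norm, which is continuous and comparable to a Hermitian norm. We write $F(H)$ when $c$ is fixed.

Let $s$ be an $H$-orthonormal basis of weight vectors, written as a column. It embeds $X$ in projective space, with induced volume form $dV_{\rm FS}=\omega_{\rm FS}^n/n!$. Put $\mu(H):=\int_X(ss^*/s^*s)\,dV_{\rm FS}$. All Hermitian matrices below commute with $T$. For such a matrix $A$, let $\|A\|$ and $\|A\|_{\rm op}$ be its Hilbert-Schmidt and operator norms. Put $f_A:=s^*As/s^*s$, and let $H_A$ be the inner product with orthonormal basis $e^{A/2}s$.

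Along the embedding given by $e^{tA/2}s$, split the holomorphic vector field generated by $A$ into its tangential and normal parts $\mathcal A^\top$ and $\mathcal A^\perp$. Then (cf. \cite{Z}, \cite{PS})
\begin{equation}
\frac{d}{dt}F(H_{tA})=\Tr A\big(\mu(H_{tA})-a_m\big),\qquad
\frac{d^2}{dt^2}F(H_{tA})=\int_X|\mathcal A^\perp|^2\,dV_{\rm FS}. \tag{2.6}
\end{equation}
If $H$ is a critical point of $F$, the metric $q\,\omega_{\rm FS}$ on $X$ is said to be {\it balanced relative to $T$}. For $T=\CC^*$ it is a balanced metric.

\medskip\noindent
{\bf Lemma 2.7.} {\em If $F$ has a critical point $H$, then $\Gamma_m\cdot c$ is closed.}

\medskip\noindent
{\em Proof}: Take $\lambda$ in $\Gamma_m$, with $\lambda(S^1)$ unitary for $H$, such that $\lim\lambda(t)c$ lies in a closed orbit. The corresponding convex function $F(H_{tA})$, $t\geq0$, is bounded above and has derivative zero at $t=0$. So it is constant. By (2.6), $\lambda$ preserves $X_m$ and hence the line $\Lambda(X)$. As the norm is constant, $\lambda$ fixes $c$. \qed

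\medskip
From now on $\theta_m$ is computed on $(M,L)$. The $T$-weights of $V_{m,b}$, and hence the numbers $a_\chi$, do not depend on $b$. So the lines $\Lambda_b:=\Lambda(M_b)$ form a $G$-line bundle $\Lambda$ over $S$, whose total space is affine. Let $b\in B_\varepsilon$ and $0\neq c\in\Lambda_b$, and suppose that $\lim\lambda(t)b$ exists. By Lemma 2.3, $\lambda(t)c$ tends to the zero section, has a nonzero limit, or diverges, according as $\theta_m(\lambda)$ is negative, zero, or positive.

\medskip\noindent
{\em Definition $2.8$.} A point $b\in S$ is {\it $\theta$-semistable} if, for each $\lambda$ in $G$ such that $\lim\lambda(t)b$ exists, we have $\theta_m(\lambda)\geq0$ for all large $m$. It is {\it $\theta$-polystable} if moreover the limit lies in $G\cdot b$ whenever $\theta_m(\lambda)$ vanishes identically in $m$.

\medskip\noindent
{\bf Lemma 2.9.} {\em There is $m_0$ with the following property. Let $m\geq m_0$, $b\in B_\varepsilon$ and $0\neq c\in\Lambda_b$. Then $\overline{G\cdot c}$ misses the zero section if and only if $b$ is $\theta$-semistable, and $G\cdot c$ is closed if and only if $b$ is $\theta$-polystable.}

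\medskip\noindent
{\em Proof}: In the cocharacter space of a maximal torus of $G$, choose a finite complete rational fan such that no weight of $E$ changes sign on a cone. Let $\lambda_1,\dots,\lambda_k$ generate its rays. Choose $m_0$ such that each $\theta_m(\lambda_j)$ has constant sign, or vanishes identically, for $m\geq m_0$.

Suppose $\lambda$ has a limit at $b$. After conjugating $\lambda$ and translating $b$, it is a positive combination of the $\lambda_j$ in the smallest cone containing it. Each of these $\lambda_j$ then has a limit at the translated point. Let $m\geq m_0$. If $b$ is not $\theta$-semistable, it follows that some $\lambda$ with a limit at $b$ has $\theta_m(\lambda)<0$. If $b$ is $\theta$-semistable, every such $\lambda$ has $\theta_m(\lambda)\geq0$, with equality only if $\theta_m(\lambda)$ vanishes identically.

The Hilbert-Mumford criterion on $\Lambda$ now gives the first assertion. It is also clear that closedness of $G\cdot c$ implies $\theta$-polystability. Conversely, let $b$ be $\theta$-polystable, and let $c'=\lim\lambda(t)c$ have a closed orbit. Then $\theta_m(\lambda)=0$, so $c'$ is nonzero and lies over $G\cdot b$. Hence $G\cdot c$ is a scalar multiple of $G\cdot c'$, and is closed. \qed

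\medskip\noindent
{\it Proof of Theorem I, assuming Theorem II.} Take $\delta\leq\varepsilon$ and $0\neq c\in\Lambda_b$. Locally on $S$, trivialize the weight subbundles of $V_{m,b}$. This maps $\Lambda$ continuously into a fixed representation of $\Gamma_m$, and points of one $G$-orbit go to one $\Gamma_m$-orbit.

If $b$ is not $\theta$-semistable, Lemma 2.9 therefore gives $0\in\overline{\Gamma_m\cdot c}$. If $b$ is $\theta$-polystable, we apply Theorem II and Lemma 2.7.

In the remaining case, choose $\lambda$ with $\lambda(S^1)\subset K$ such that $c'=\lim\lambda(t)c$ has a closed $G$-orbit. Then $c'\neq0$ lies over a $\theta$-polystable point $b'\notin G\cdot b$ with $|b'|\leq\delta$. So $\overline{\Gamma_m\cdot c}$ contains the nonzero closed orbit $\Gamma_m\cdot c'$, and $(M_b,L_b^m)$ is semistable. Since $\dim G_{b'}>\dim G_b$, the two $\Gamma_m$-orbits are different by (2.2). Hence $(M_b,L_b^m)$ is not polystable. \qed

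\section{Proof of Theorem II}

By Lemma 2.9, the existence statement amounts to the following.

\medskip\noindent
{\em Assertion$:$ There are $\delta>0$ and $m_0$ such that, if $|b|\leq\delta$, $m\geq m_0$, and the $G$-orbit of $0\neq c\in\Lambda_b$ is closed, then $F(c,\cdot\,)$ has a critical point.}

\medskip
Fix an integer $p\geq 2n+5$, and put $R:=q^{n+2}$. Constants $C$, error terms $O(\cdot)$ and the condition $m\gg1$ are uniform in $b\in B_\varepsilon$, but may depend on $p$. We shrink $\varepsilon$ in Steps 1 and 4, independently of $p$, and keep it fixed afterwards.

A Hermitian metric on a line bundle is described by its {\it potential} $\psi$, the logarithm of the squared norm on the dual bundle. Its curvature is $\omega_\psi=(\sqrt{-1}/2\pi)\,\partial\bar\partial\psi$, and $dV=\omega_\psi^n/n!$. Norms and the Laplacian $\Delta$ refer to $g_{i\bar j}=\psi_{i\bar j}$, and we put $\sigma(\psi):=\frac12g^{i\bar j}R_{i\bar j}$. Let $\mathcal Df:=\bar\partial\,\operatorname{grad}^{1,0}f$. All functions and potentials are real and $T_c$-invariant.

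\medskip\noindent
{\em Step $1$}. We first solve the extremal equation modulo $\fp$. Extend $h_0$ to a $K$-invariant metric on $\mathcal L$ over $P$, with potential $\psi_0$. Its curvature is positive on $M_b$ for small $b$. For $\xi\in\fp$, define a function on $P$ by
$$
\varphi_\xi:=\frac{d}{dt}\Big|_{t=0}\exp(t\xi/2)^*\psi_0 .
$$
On $M$, the map $\xi\mapsto\varphi_\xi$ is an isomorphism onto the kernel of $\mathcal D$ on invariant real functions. Moreover $\sigma(\psi_0)=\varphi_{\xi_0}$ on $M$ for some $\xi_0\in\ft$.

Fix a linear projection $\xi\mapsto\xi'$ of $\fp$ onto $\ft$. For a function $u$ on $M_b$, put
$$
\varphi_\xi[u]:=\varphi_\xi+\frac{d}{dt}\Big|_{t=0}\exp(t\xi'/2)^*u .
$$
For $\xi\in\ft$, this is the Hamiltonian of $\xi$ for the potential $\psi_0+u$. Consider the equations
\begin{equation}
\sigma(\psi_0+u)=\varphi_\xi[u],\qquad \int_{M_b}u\,\varphi_\eta\,\omega_{\psi_0}^n=0\quad\text{for all }\eta\in\fp . \tag{3.1}
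\end{equation}
We transport them to $M$ by the nearest point projection $M_b\to M$ of a $K$-invariant metric on $P$. At $b=0$ and $(u,\xi)=(0,\xi_0)$, the first equation has the linearization $(u,\xi)\mapsto-\frac12\mathcal D^*\mathcal Du-\varphi_\xi$. So the linearized system is invertible in H\"older spaces. The implicit function theorem gives solutions $(u_b,\xi_b)$, continuous in $b$ in the $C^\infty$ topology, at which the linearization stays invertible. Put $\psi_b:=\psi_0+u_b$.

We also need derivatives along orbits. For $g\in G$ near the identity, pull back the equations for $gb$ to $M_b$ by $g$. This replaces $\psi_0$ and $\varphi_\xi$ by $g^*\psi_0$ and $g^*\varphi_\xi$, which depend smoothly on $g$. Hence $g^*u_{gb}$ and $\xi_{gb}$ are smooth in $g$, and their derivatives are continuous in $b$. Since $g^*u_{gb}=0$ for $b=0$, the function
$$
\dot\psi_\eta:=\frac{d}{dt}\Big|_{t=0}\exp(t\eta/2)^*\psi_{\exp(t\eta/2)b},\qquad\eta\in\fp,
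$$
tends to $\varphi_\eta$ as $b\to0$. So for small $\varepsilon$,
\begin{equation}
\int_{M_b}\varphi_\eta[u_b]^2\,dV\geq C^{-1}|\eta|^2,\qquad
\int_{M_b}\dot\psi_\eta\,\varphi_\eta[u_b]\,dV\geq C^{-1}|\eta|^2 . \tag{3.2}
\end{equation}

\medskip\noindent
{\em Step $2$}. Let $\psi=\psi_0+u$ be a potential of positive curvature on $M_b$. Let $H(\psi)$ be the $L^2$ inner product on $V_{m,b}$, with orthonormal basis $s$. Put
$$
\rho:=s^*s\,e^{-m\psi},\qquad \cT(f):=\int f\,ss^*e^{-m\psi}\,dV,\qquad D:=1-q\Delta .
$$
The Bergman function has the expansion $\rho\sim m^n(1+q\sigma(\psi)+\cdots)$ in $C^\infty$, whose coefficients are local curvature expressions. The expansion is uniform when the complex structure and the metric vary in a $C^\infty$-compact set (cf. \cite{DLM}, Theorem 1.1). Directly from the definitions,
\begin{equation}
\mu(H(\psi))=\cT(\beta),\qquad \beta:=\frac{dV_{\rm FS}}{\rho\,dV}\sim1-q\sigma(\psi)+\cdots . \tag{3.3}
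\end{equation}
For functions $f,f'$ bounded in $C^1$, we have
\begin{equation}
\|\cT(f)\|_{\rm op}\leq\sup|f|,\qquad \Tr\cT(f)\cT(f')=m^n\Big(\int ff'\,dV+O(q)\Big). \tag{3.4}
\end{equation}
Indeed, $\int f^2\rho\,dV-\Tr\cT(f)^2$ is the sum of the squared distances of the sections $fs_i$ from $V_{m,b}$. By H\"ormander's estimate it is at most $Cq\int|\bar\partial f|^2\rho\,dV$. Polarization then gives (3.4).

If $\psi$ moves with velocity $\dot\psi$, differentiating the $L^2$ product shows that $H(\psi)$ moves with velocity
\begin{equation}
A=m\,\cT(D\dot\psi). \tag{3.5}
\end{equation}
Apply this to the flow of $\tau\in\ft$. We see that $\tau\mapsto\cT(D\varphi_\tau[u])$ is an isomorphism onto $\ft_m$ which depends on neither $b$ nor $u$. Hence
$$
a_m=1-q\,\cT(D\varphi_{\tau_m}[u])
$$
for some $\tau_m\in\ft$ independent of $b$ and $u$. Since $T$ fixes $c$, the matrix $\mu-a_m$ is orthogonal to $\ft_m$ by (2.6). Using this on $(M,\psi_0)$, together with (3.3) and (3.4), we get $\tau_m=\xi_0+O(q)$. Therefore, for every $\psi$,
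\begin{equation}
\mu(H(\psi))-a_m=-q\,\cT\big(\tilde\sigma(\psi)+O(q)\big),\qquad \tilde\sigma(\psi):=\sigma(\psi)-\varphi_{\xi_0}[u]. \tag{3.6}
\end{equation}

\medskip\noindent
{\em Step $3$}. Following \cite{D}, we construct approximate solutions. We look for polynomials in $q$,
$$
u_{m,b}=u_b+\sum_{j=1}^{p}q^ju^{(j)}_{b},\qquad \xi_{m,b}=\xi_b+\sum_{j=1}^{p}q^j\xi^{(j)}_{b},
$$
such that the potential $\psi_{m,b}:=\psi_0+u_{m,b}$ satisfies
$$
\beta=1-q\,D\varphi_{\xi_{m,b}}[u_{m,b}]+O(q^p).
$$
The coefficient of $q$ is (3.1). The coefficient of $q^{j+1}$ is the linearization of (3.1) applied to $(u_b^{(j)},\xi_b^{(j)})$, plus terms already determined. So the coefficients can be found one after another. Like $u_b$, they are continuous in $b$, together with their derivatives along orbits.

Put $H_{m,b}:=H(\psi_{m,b})$ and $\tilde\varphi_\eta:=D\varphi_\eta[u_{m,b}]$. Then
\begin{equation}
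\mu(H_{m,b})-a_m=-q\,\cT(\tilde\varphi_{\xi_{m,b}-\tau_m})+\cT(O(q^p)). \tag{3.7}
\end{equation}
By (3.2) and (3.4), the norm $\|\cT(\tilde\varphi_\eta)\|$ is comparable to $m^{n/2}|\eta|$. Let $\fq_{m,b}$ be the space of Hermitian matrices orthogonal to all $\cT(\tilde\varphi_\eta)$, $\eta\in\fp$. It has codimension $\dim\fp$, and depends continuously on $b$. By (3.7),
\begin{equation}
\big|\Tr A\big(\mu(H_{m,b})-a_m\big)\big|\leq Cq^{p-n}\|A\|,\qquad A\in\fq_{m,b}. \tag{3.8}
\end{equation}

\medskip\noindent
{\em Step $4$}. Write $H=H_{m,b}$. We claim that, for small $\varepsilon$ and $m\gg1$,
\begin{equation}
F(H_A)-F(H)\geq C^{-1}q^2\|A\|^2-Cq^{p-n}\|A\| \tag{3.9}
\end{equation}
for all $A\in\fq_{m,b}$ with $\|A\|\leq R$. The proof adapts that of \cite{PS}.

Around any point, take a holomorphic frame in which the local potential is $O(|z|^2)$. On the ball of radius $m^{-1/2}$, the function $s^*s$ is then comparable to $m^n$. Cauchy's estimates give, for every Hermitian matrix $Q$,
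\begin{equation}
\|f_Q\|_{C^k}\leq C_k\,m^{k/2}\|Q\| . \tag{3.10}
\end{equation}

Fix $t\in[0,1]$, and let $\omega_t$ be $q$ times the Fubini-Study metric induced by $e^{tA/2}s$. Its potential is $\psi_{m,b}+q\log\rho+q\log(1+f_Q)$, where $Q=e^{tA}-1$. By (3.10), $\omega_t-\omega_{\psi_b}=O(q)$ in $C^2$, and
\begin{equation}
\mu(H_{tA})=e^{tA/2}\,\cT\big(\beta+O(\|A\|)\big)\,e^{tA/2}\geq1/2 . \tag{3.11}
\end{equation}

Let $f:=s^*Ae^{tA}s/s^*e^{tA}s$, and let $I:=\int|\mathcal A^\perp|^2dV_{\rm FS}$ be the second derivative in (2.6). The field $\mathcal A^\top$ is the $(1,0)$-gradient of $f$ for the metric $m\omega_t$. Its $\bar\partial$-derivative is the adjoint of the second fundamental form applied to $\mathcal A^\perp$. By the Gauss equation and the $C^2$ bound for $\omega_t$, the second fundamental form is bounded. After rescaling to $\omega_t$, this gives
$$
\|\mathcal Df\|^2_{L^2(\omega_t)}\leq Cm^{2-n}I .
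$$

On $(M,\omega_0)$ we have the elliptic estimate
$$
\|f\|_{W^{2,2}}\leq C\Big(\|\mathcal Df\|_{L^2}+\max_{|\eta|=1}\Big|\int f\varphi_\eta\,dV\Big|\Big).
$$
It persists under small perturbations of the coefficients of $\mathcal D$ and of the measures $\varphi_\eta dV$. So for small $\varepsilon$ and $m\gg1$, it holds on $(M_b,\omega_t)$ with the measures $q^n\rho\,\tilde\varphi_\eta\,dV$. Now
$$
\int f_A\,\rho\,\tilde\varphi_\eta\,dV=\Tr A\cT(\tilde\varphi_\eta)=0,\qquad |f-f_A|\leq CR\|A\| .
$$
Hence $\|f\|^2_{W^{1,2}}\leq Cm^{2-n}I+CR^2\|A\|^2$.

Finally, $z^*A^2z/z^*z=f^2+|\mathcal A^\top|^2+|\mathcal A^\perp|^2$ at $z=e^{tA/2}s$. Integrating and using (3.11), we obtain
\begin{align*}
\tfrac12\|A\|^2\leq\Tr A^2\mu(H_{tA})&\leq Cm^n\|f\|^2_{W^{1,2}}+I\\
&\leq Cm^2I+Cm^nR^2\|A\|^2 .
\end{align*}
Since $m^nR^2\to0$, we have $I\geq C^{-1}q^2\|A\|^2$. Together with (2.6) and (3.8), this proves (3.9).

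\medskip\noindent
{\em Step $5$}. We next compare $F$ with the K-energy. Along a smooth path of potentials on $M_b$, formulas (2.6) and (3.4)--(3.6) give
$$
q^n\frac{d}{dt}F(H(\psi))=-\int\dot\psi\,\tilde\sigma(\psi)\,dV+O(q).
$$
Hence the limit
\begin{equation}
\cK(\psi',\psi):=\lim_{m\to\infty}q^n\big\{F(H(\psi'))-F(H(\psi))\big\} \tag{3.12}
\end{equation}
exists, uniformly for $(b,\psi,\psi')$ in a compact set. It is the difference of the modified K-energies. It is continuous in $(b,\psi,\psi')$ and satisfies the cocycle identity.

Write $H(\psi')=H(\psi)_A$, so that $\|A\|_{\rm op}\leq m\sup|\psi'-\psi|+O(1)$. By convexity, the expression in braces is at least $\Tr A(\mu(H(\psi))-a_m)$. Using (3.6) and letting $m\to\infty$, we get
\begin{equation}
\cK(\psi',\psi)\geq-\frac{c_1(L)^n}{n!}\,\sup|\psi'-\psi|\cdot\sup|\tilde\sigma(\psi)| . \tag{3.13}
\end{equation}
This is a weak form of Chen's inequality \cite{C}; for its proof by quantization, compare \cite{CS}.

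\medskip\noindent
{\em Step $6$}. Let $\mathcal N:=\{b\in S;\ 0\in\overline{G\cdot b}\}$. This is the closed set on which all invariant polynomials take their value at $0$. We show that, if $0\neq b\in\mathcal N\cap B_\varepsilon$, then $c_1(L_b)$ contains no extremal metric.

Let $T'\supset T$ be a maximal torus of $G_b$. By (2.2), it is a maximal torus of $\Aut(M_b,L_b)$. By Kempf \cite{Ke}, there is $\lambda$ commuting with $T'$ such that $\lambda(t)b\to0$. This gives a smooth $T'$-equivariant test configuration for $M_b$ with central fibre $M$. On $M$, the Futaki invariant is the Futaki-Mabuchi inner product with the extremal field, which lies in $\Lie T\subset\Lie T'$. So the Donaldson-Futaki invariant relative to $T'$ is zero.

By Stoppa and Sz\'ekelyhidi \cite{SS}, a polarized manifold with an extremal metric is K-polystable relative to a maximal torus. If $M_b$ had such a metric, our configuration would therefore be a product. The $T$-actions on its fibres would then be conjugate, by the rigidity of tori. By (2.2) this gives $G_b=G$, and hence $b=0$, a contradiction.

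\medskip\noindent
{\em Step $7$}. We now show that the energy can be lowered by moving inwards from the sphere $\Sigma:=\{b\in S;\ |b|=\varepsilon\}$, near $\mathcal N$. The use of (3.13) here follows Tosatti \cite{To}.

Let $b\in\mathcal N\cap\Sigma$ and $\lambda(t)b\to0$. For small $t>0$, put $\psi^t:=\lambda(t)^*\psi_{\lambda(t)b}$, a potential on $M_b$. Then $\sup|\psi^t-\psi_b|=O(|\log t|)$. The family $M_{\lambda(t)b}$ is smooth across $t=0$, so Step 1 gives $\xi_{\lambda(t)b}-\xi_0=O(t)$. Since $\lambda$ commutes with $T$, (3.1) yields $\sup|\tilde\sigma(\psi^t)|=O(t)$.

By Step 6, $\tilde\sigma(\psi_b)\not\equiv0$. So there is a potential $\psi'$ with $\cK(\psi',\psi_b)<0$. By (3.13),
$$
\cK(\psi^t,\psi_b)=\cK(\psi',\psi_b)-\cK(\psi',\psi^t)\leq\cK(\psi',\psi_b)+O(t|\log t|)<0
$$
for small $t$. Thus some $g\in G$ satisfies $|gb|<\varepsilon$ and $\cK(g^*\psi_{gb},\psi_b)<0$.

These conditions are open in $b$, and $\mathcal N\cap\Sigma$ is compact. Hence there are $\gamma>0$, a finite subset of $G$, and a neighbourhood $U$ of $\mathcal N\cap\Sigma$ in $\Sigma$ with the following property. For each $b\in U$, some $g$ in the finite set satisfies $|gb|<\varepsilon$ and $\cK(g^*\psi_{gb},\psi_b)\leq-2\gamma$. By the uniformity in (3.12), for $m\gg1$ and $0\neq c\in\Lambda_b$,
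\begin{equation}
F(gc,H_{m,gb})\leq F(c,H_{m,b})-\gamma\,m^n . \tag{3.14}
\end{equation}

Choose $\delta\in(0,\varepsilon)$ such that $(G\cdot B_\delta)\cap\Sigma\subset U$. This is possible, since otherwise we would find a point of $\Sigma\setminus U$ at which all invariant polynomials take their value at $0$.

\medskip\noindent
{\em Step $8$}. We prove the Assertion. Let $|b|\leq\delta$, and let $G\cdot c$ be closed. Consider the function
$$
(c',A)\mapsto F\big(c',(H_{m,b'})_A\big),
$$
where $c'\in G\cdot c$ lies over a point $b'\in B_\varepsilon$, and $A\in\fq_{m,b'}$ satisfies $\|A\|\leq R$. It is continuous. Since $G\cdot c$ is closed and misses the zero section, its sublevel sets are compact. So it attains a minimum at some $(c_1,A_1)$, lying over a point $b_1$.

Comparing with $(c_1,0)$, we obtain from (3.9)
\begin{equation}
\|A_1\|\leq Cq^{p-n-2}<R . \tag{3.15}
\end{equation}
Also by (3.9), the minimum is at least $F(c_1,H_{m,b_1})-1$. If $|b_1|=\varepsilon$, then $b_1\in U$, and (3.14) gives a smaller value. Hence $|b_1|<\varepsilon$.

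It remains to show that the competitors near $(c_1,A_1)$, pulled back to $M_{b_1}$, fill an open set of invariant inner products. Put $H:=H_{m,b_1}$. For small $\eta\in\fp$ and $g=\exp(\eta/2)$, write $g^*H_{m,gb_1}=H_{Y(\eta)}$. In the basis $e^{Y(\eta)/2}s$, the pull-back of $\fq_{m,gb_1}$ is a space of Hermitian matrices. Let $\Pi_\eta$ be the orthogonal projection onto it. The competitor $(gc_1,\Pi_\eta A)$ then corresponds to the inner product $H_{\log\Psi(\eta,A)}$, where
$$
\Psi(\eta,A):=e^{Y(\eta)/2}\,e^{\Pi_\eta A}\,e^{Y(\eta)/2},\qquad A\in\fq_{m,b_1}.
$$

By (3.5), the derivative of $Y$ at $0$ is $\dot Y(\eta)=m\,\cT(\dot\psi_\eta+O(q|\eta|))$. By (3.2) and (3.4),
$$
\|\dot Y(\eta)\|\leq Cm^{1+n/2}|\eta|,\qquad \Tr\dot Y(\eta)\cT(\tilde\varphi_\eta)\geq C^{-1}m^{n+1}|\eta|^2 .
$$
Since $A$ is orthogonal to $\cT(\tilde\varphi_\eta)$, it follows that
\begin{equation}
\|\dot Y(\eta)+A\|\geq C^{-1}\big(m^{1+n/2}|\eta|+\|A\|\big). \tag{3.16}
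\end{equation}

The kernel of $\Pi_\eta$ is spanned by the pull-backs of the matrices $\cT(\tilde\varphi_\zeta)$, with $\zeta$ in a basis of $\fp$. Their Gram matrix is comparable to $m^n$ times the identity. Their derivatives at $\eta=0$ have operator norm $O(m)$, and hence Hilbert-Schmidt norm $O(m^{1+n/2})$. So the derivative of $\Pi_\eta$ is $O(m)$. Consequently the differential of $\Psi$ at $(0,A_1)$ differs from $(\eta,A)\mapsto\dot Y(\eta)+A$ by at most
$$
C\|A_1\|\big(m^{1+n/2}|\eta|+\|A\|\big).
$$
By (3.15) and (3.16), this differential is injective for $m\gg1$. By counting dimensions, it is bijective.

Therefore $F(c_1,\cdot\,)$ has a local minimum at $H_{A_1}$. As $c_1\in G\cdot c$, the Assertion follows. \qed

\medskip\noindent
{\em Proof of the convergence}: Suppose in addition that $b\in\mathcal N$. Then $b_1=b_1(m)$ lies in the compact set $\mathcal N\cap B_\varepsilon$. We have $\mu(H_{A_1})=a_m$, so (3.11) and (3.15) give $\|\mu(H)-a_m\|_{\rm op}=O(q^2)$. By (3.7) and (3.4), $\xi_{m,b_1}-\tau_m=O(q)$. Hence $\xi_{b_1}\to\xi_0$.

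At any limit point $b_\infty$ of the sequence $b_1(m)$, equation (3.1) therefore says that $\psi_{b_\infty}$ is extremal. By Step 6, $b_\infty=0$. Thus $b_1(m)\to0$, and the K\"ahler manifolds $(M_{b_1},\omega_{\psi_{b_1}})$ converge to $(M,\omega_0)$. Each $(M_{b_1},L_{b_1})$ is isomorphic to $(M_b,L_b)$.

By (3.10) and (3.15), the balanced metric differs from $\omega_{\psi_{b_1}}$ by $O(q)$ in $C^k$, provided $p\geq 2n+5+k$. The numbers $\varepsilon$ and $\delta$ do not depend on $p$. Letting $p$ grow sufficiently slowly with $m$, we obtain convergence in $C^\infty$. This completes the proof of Theorem II. \qed

\section{Proof of Main Theorem}

In this section $\omega_0$ is cscK and $T=\CC^*$.

\medskip\noindent
{\bf Lemma 4.1.} {\em {\rm(i)} Suppose $(X,L)$ has a smooth test configuration with central fibre $M$, inducing the action $\lambda$ on $M$. Then $(X,L)\cong(M_b,L_b)$ for arbitrarily small $b$ with $\lambda(t)b\to0$.

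{\rm(ii)} Suppose $(X,L)\cong(M_{b_j},L_{b_j})$ for a sequence $b_j\to0$. Then $(X,L)$ has a smooth test configuration with central fibre $M$.}

\medskip\noindent
{\em Proof}: (i) Trivialize equivariantly the direct images of the $r$-th and $(r+1)$-th powers of the polarization. This represents $X$ by a point $x\in\mathcal H$ with $\lambda(t)x\to[M]$. Near $t=0$, the disc $\lambda(t)x$ lifts uniquely through (2.1), so the lift is equivariant. Its $E$-component gives the required points $b$.

(ii) Let $Z$ be the intersection of $S$ with the $\Gamma$-orbit representing $X$. By (2.1) and (2.2), $Z$ has dimension $\dim G-\dim G_b$ at each of its points $b$ near $0$. So for large $j$, the orbit $G\cdot b_j$ is dense in an irreducible component of $Z$. There are finitely many components, so one orbit contains infinitely many $b_j$. Its closure contains $0$, and the Hilbert-Mumford criterion gives the configuration. \qed

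\medskip\noindent
{\em Proof of $(2)$}: For $m\gg1$, a given smooth test configuration is induced by a one-parameter subgroup of $\GL(V_m)$, whose normalized Chow weight is a positive multiple of $\Ch(m)$ (cf. \cite{RT}). If $X_m$ is semistable for infinitely many $m$, the rational function $\Ch(m)$ is therefore eventually nonnegative. If $X_m$ is polystable for infinitely many $m$ and $\Ch\equiv0$, the limit Chow point lies in the orbit of that of $X_m$, so $X_0\cong X$. This direction does not use analytic semistability.

Conversely, by Lemma 4.1 (i) write $X\cong M_b$ with $b\in\mathcal N\cap B_\delta$. Every $\lambda$ with a limit $b'$ at $b$ defines a smooth test configuration. By Lemma 2.3, it satisfies $d_0m^{n+1}\Ch(m)=\theta_m(\lambda)$. So if $X$ is Gieseker semistable, then $b$ is $\theta$-semistable.

Suppose $X$ is Gieseker polystable and $\theta_m(\lambda)\equiv0$. We may assume $|b'|\leq|b|$. Then $M_{b'}\cong M_b$, and the dimension of $\Aut(X,L)$ does not depend on the ample line bundle $L$. By (2.2), $\dim G_{b'}=\dim G_b$, and so $b'\in G\cdot b$. Thus $b$ is $\theta$-polystable. In both cases Theorem I applies. \qed

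\medskip\noindent
{\em Proof of $(1)$}: Under (a), we have just found a $\theta$-polystable point $b\in\mathcal N\cap B_\delta$ with $X\cong M_b$. Theorem II then gives (b), and (b) clearly implies (c).

Assume (c), and let $(M,\omega_0)$ be the limit. By Lemma 2.7 and the first part of the preceding proof, $X$ is Gieseker polystable.

The pull-backs of $L$ eventually have the same real Chern class, and so have finitely many topological types. The torus of flat unitary connections is compact. So after passing to a subsequence and applying gauge transformations, their Chern connections converge. The limit is a Hermitian holomorphic line bundle on $M$ with curvature $\omega_0$.

The Bergman function of a balanced metric is constant. By the uniform expansion in Step 2, the scalar curvature of $\omega_m$ is therefore constant up to $O(q)$. Hence $\omega_0$ is cscK.

With $r$ chosen as in Section 2, the higher cohomology vanishes in the limit. So the spaces of holomorphic sections of the $r$-th and $(r+1)$-th powers converge. Thus $X$ is represented by points of $\mathcal H$ tending to $[M]$. By (2.1) and Lemma 4.1 (ii), $X$ is analytically semistable. \qed

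\medskip\noindent
{\em Remark $4.2$}. Both outcomes in Theorem I occur for manifolds without cscK metrics. The following example is modelled on the computation in \cite{DZ}.

Fix four distinct points $x_i$ on an elliptic curve $\mathcal E$. Let $X(z_1,\dots,z_4)$ be the blow-up of $\mathcal E\times\PP^1$ at the points $(x_i,z_i)$, with exceptional curves $E_i$. Take the class of bidegree $(\alpha,1)$ minus $\sum e_iE_i$, and put $M:=X(0,0,\infty,\infty)$. Modulo scalars, the group $G$ of $M$ is $\CC^*$.

By \cite{BJT}, Corollary B, if an extremal manifold is blown up at fixed points of a maximal torus, then all K\"ahler classes close to the pulled-back class contain extremal metrics. So $M$ has an extremal metric whenever $\alpha$ is close to $1$ and the $e_i>0$ are small.

Put $s_k:=\sum_ie_i^k$, $t_k:=e_1^k+e_2^k-e_3^k-e_4^k$ and $y:=t_2-2t_3/3$. Consider the action $z\mapsto tz$, linearized so that $z^j$ has weight $m/2-j$. Removing the jets of order less than $me_i$ at the four points, we find
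\begin{align*}
d(m)&=(\alpha-s_2/2)\,m^2+(\alpha-s_1/2)\,m,\\
-w(m)/m&=y\,m^2/4+t_1m/4+t_1/6 .
\end{align*}
The Futaki invariant vanishes, so that the extremal metric is cscK, exactly when
\begin{equation}
y\,(\alpha-s_1/2)=t_1(\alpha-s_2/2). \tag{4.3}
\end{equation}
In that case $\Ch(m)=t_1/(6\,d(m))$.

For $\alpha=1$ and $(e_i)=(3\kappa,\kappa,2\kappa,2\kappa-x)$ with $\kappa$ small, the intermediate value theorem gives a solution of (4.3) with $t_1=x\in(\kappa^2,3\kappa^2)$. There $y-t_1=(ys_1-t_1s_2)/2>0$. So near this solution, (4.3) expresses $\alpha$ as a rational function of the $e_i$. We can therefore choose a rational solution with $t_1>0$, and let $L$ be an integral multiple of the class.

The surface $X_+:=X(0,1,\infty,\infty)$ degenerates to $M$ under $z\mapsto tz$, and $X_-:=X(0,0,1,\infty)$ does so under the inverse action. Neither has a nontrivial holomorphic vector field. By Lemma 4.1 (i), they are represented by nonzero points $b_\pm\in\mathcal N$ which tend to $0$ under these two actions. Modulo scalars, the only one-parameter subgroups with a limit at $b_+$ are the nonnegative multiples of the first action. Since $t_1>0$, the point $b_+$ is $\theta$-polystable, while $b_-$ is not $\theta$-semistable.

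Hence, for all $m\gg1$, the surface $X_+$ is Chow stable and $X_-$ is Chow unstable. By Step 6, neither has a cscK metric in $c_1(L)$. The balanced metrics of $X_+$ converge modulo diffeomorphisms to the cscK surface $M$, which is itself asymptotically Chow unstable.

\begin{thebibliography}{DLM}
\bibitem[B]{B} T. Br\"onnle, {\it Deformation constructions of extremal metrics}, thesis, Imperial College London, 2011.
\bibitem[BJT]{BJT} S. Boucksom, M. Jonsson and A. Trusiani, {\it Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.
\bibitem[Ca]{Ca} E. Calabi, {\it Extremal K\"ahler metrics II}, in Differential geometry and complex analysis, Springer, 1985.
\bibitem[C]{C} X. Chen, {\it Space of K\"ahler metrics III}, Invent. Math. 175 (2009).
\bibitem[CS]{CS} X. Chen and S. Sun, {\it Space of K\"ahler metrics (V): K\"ahler quantization}, in Metric and differential geometry, Birkh\"auser, 2012.
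\bibitem[DLM]{DLM} X. Dai, K. Liu and X. Ma, {\it On the asymptotic expansion of Bergman kernel}, J. Differential Geom. 72 (2006).
\bibitem[DZ]{DZ} A. Della Vedova and F. Zuddas, {\it Scalar curvature and asymptotic Chow stability of projective bundles and blowups}, arXiv:1009.5755.
\bibitem[De]{De} R. Dervan, {\it Stability conditions for polarised varieties}, arXiv:2103.03177.
\bibitem[D]{D} S. K. Donaldson, {\it Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).
\bibitem[F]{F} A. Futaki, {\it Asymptotic Chow semi-stability and integral invariants}, Internat. J. Math. 15 (2004).
\bibitem[H]{H} Y. Hashimoto, {\it Quantisation of extremal K\"ahler metrics}, arXiv:1508.02643.
\bibitem[KR]{KR} J. Keller and J. Ross, {\it A note on Chow stability of the projectivization of Gieseker stable bundles}, J. Geom. Anal. 24 (2014).
\bibitem[Ke]{Ke} G. Kempf, {\it Instability in invariant theory}, Ann. of Math. 108 (1978).
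\bibitem[Ki]{Ki} A. D. King, {\it Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford 45 (1994).
\bibitem[L]{L} N. C. Leung, {\it Einstein type metrics and stability on vector bundles}, J. Differential Geom. 45 (1997).
\bibitem[M1]{M1} T. Mabuchi, {\it An energy-theoretic approach to the Hitchin-Kobayashi correspondence for manifolds, I}, Invent. Math. 159 (2005).
\bibitem[M2]{M2} T. Mabuchi, {\it An energy-theoretic approach to the Hitchin-Kobayashi correspondence for manifolds, II}, Osaka J. Math. 46 (2009).
\bibitem[M3]{M3} T. Mabuchi, {\it Asymptotic polybalanced kernels on extremal K\"ahler manifolds}, arXiv:1610.09632.
\bibitem[Mu]{Mu} D. Mumford, {\it Stability of projective varieties}, Enseign. Math. 23 (1977).
\bibitem[OSY]{OSY} H. Ono, Y. Sano and N. Yotsutani, {\it An example of asymptotically Chow unstable manifolds with constant scalar curvature}, arXiv:0906.3836.
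\bibitem[PS]{PS} D. H. Phong and J. Sturm, {\it Scalar curvature, moment maps, and the Deligne pairing}, Amer. J. Math. 126 (2004).
\bibitem[RT]{RT} J. Ross and R. Thomas, {\it A study of the Hilbert-Mumford criterion for the stability of projective varieties}, J. Algebraic Geom. 16 (2007).
\bibitem[ST]{ST} Y. Sano and C. Tipler, {\it A moment map picture of relative balanced metrics on extremal K\"ahler manifolds}, arXiv:1703.09458.
\bibitem[Se]{Se} R. Seyyedali, {\it Relative Chow stability and extremal metrics}, arXiv:1610.07555.
\bibitem[SS]{SS} J. Stoppa and G. Sz\'ekelyhidi, {\it Relative K-stability of extremal metrics}, J. Eur. Math. Soc. 13 (2011).
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, {\it The K\"ahler-Ricci flow and K-polystability}, Amer. J. Math. 132 (2010).
\bibitem[To]{To} V. Tosatti, {\it The K-energy on small deformations of constant scalar curvature K\"ahler manifolds}, in Advances in geometric analysis, International Press, 2012.
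\bibitem[W]{W} X. Wang, {\it Balance point and stability of vector bundles over a projective manifold}, Math. Res. Lett. 9 (2002).
\bibitem[Z]{Z} S. Zhang, {\it Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).
\end{thebibliography}

\end{document}
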